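\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\X}{\mathcal X}
\newcommand{\hA}{\widehat A}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Large-scale estimates for degenerate equations]{Large-scale Lipschitz estimates and harmonic measures in homogenization of degenerate elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study operators $\cL_\e(u)=-\nabla\cdot A(X/\e,\nabla u)$ of $p$-Laplace type for all $1<p<\infty$. They may be degenerate or singular, and they are only measurable in space. We prove the large-scale Lipschitz estimate, in the interior and at the boundary of $C^{1,\mu}$ or convex domains, when $A$ is periodic or is stationary with a finite range of dependence. We also obtain an algebraic rate of homogenization. In the random case the minimal scale has stretched exponential moments of every order below the dimension. In Lipschitz domains, for periodic variational operators, we show that the large-scale $\cL_\e$-harmonic measure satisfies a reverse H\"older inequality. The Lipschitz estimates use no $C^1$ regularity for the homogenized equation. They rest on a stability property of the Lipschitz constant of its solutions, proved by De Giorgi iteration on Lipschitz envelopes.
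\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivations}
Let $d\ge2$ and $1<p<\infty$. This paper is about the scalar operators
\[
\cL_\e(u)=-\nabla\cdot A(X/\e,\nabla u),\qquad \e>0.
\]
The model is $A(Y,\xi)=a(Y)|\xi|^{p-2}\xi$, with $a$ measurable and bounded between two positive constants. In general $A$ is measurable in $Y$ and vanishes at $\xi=0$. We fix $\Lambda\ge1$, $\beta\ge\max\{2,p\}$ and $0<\alpha\le\min\{1,p-1\}$, and impose three conditions.
\begin{itemize}
\item Monotonicity:
\begin{equation}\label{mono}
(A(Y,\xi)-A(Y,\xi'))\cdot(\xi-\xi')\ge\Lambda^{-1}(|\xi|+|\xi'|)^{p-\beta}|\xi-\xi'|^\beta .
\end{equation}
\item Continuity:
\begin{equation}\label{cont}
|A(Y,\xi)-A(Y,\xi')|\le\Lambda(|\xi|+|\xi'|)^{p-1-\alpha}|\xi-\xi'|^\alpha .
\end{equation}
\item Stationarity and finite range: $A$ is a random field with a $\Z^d$-invariant law, and
\begin{equation}\label{range}
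A|_{U\times\R^d}\text{ and }A|_{V\times\R^d}\text{ are independent whenever }\dist(U,V)\ge1.
\end{equation}
\end{itemize}
A deterministic $\Z^d$-periodic field satisfies the third condition, so periodic homogenization is a special case. The first two conditions also allow the orthotropic field $(a_i(Y)|\xi_i|^{p-2}\xi_i)_{i\le d}$ and fields without a potential.

For linear periodic operators, Avellaneda and Lin \cite{AL} proved what is now written as
\begin{equation}\label{lip}
\fint_{B_r}|\nabla u_\e|^p\le C\fint_{B_1}|\nabla u_\e|^p\qquad(\e\le r\le1),
\end{equation}
with $p=2$, for solutions of $\cL_\e(u_\e)=0$ in $B_1$. This is the basic estimate of large-scale regularity theory. Shen and Zhuge \cite{SZ}, building on \cite{KS}, recently took it as the model for a boundary theory with bounded measurable coefficients. They introduced large-scale harmonic measures and nontangential maximal functions, and estimated them in Lipschitz domains. In their arguments the difference of two translates of a solution replaces its derivative. Other recent linear results treat random coefficients on domains \cite{BFJR} and quasiperiodic coefficients \cite{NWXZ}.

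For nonlinear equations with quadratic growth and uniform ellipticity, \eqref{lip} is known; see Moser and Struwe \cite{MS} for the periodic case, and Armstrong and Smart \cite{AS} and Armstrong and Mourrat \cite{AM} for the random case. Much less is known for $p\neq2$. Clozeau and Gloria \cite{CG} obtained convergence rates in random media for a range of $p\ge2$, assuming that the field does not degenerate at $\xi=0$. The closest work we know is that of Koch and Sch\"affner \cite{KoS} on periodic operators. They prove large-scale $L^t$ gradient estimates with $t<\infty$ for degenerate and singular equations, and the Lipschitz estimate for non-degenerate ones. To our knowledge, \eqref{lip} has remained open for the periodic $p$-Laplacian. In the degenerate random case we know of neither \eqref{lip} nor an algebraic rate.

The difficulty is the following. The compactness method of \cite{AL} and the Campanato iteration of \cite{AS} borrow a $C^{1,\theta}$ estimate from the homogenized equation. Even for the model operator, the structure that the homogenized field is known to inherit is of the type \eqref{mono}--\eqref{cont}. This class contains the orthotropic $p$-Laplacian, for which the Lipschitz bound alone is a difficult theorem \cite{BBLV}, and we know of no $C^1$ theory for it. We prove \eqref{lip} without such a theory.

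\subsection{Statement of main results}
Conditions \eqref{mono}--\eqref{range} are assumed throughout. Fix $q>d$ and $s\in(0,d)$.

\begin{theorem}\label{thm.int}
For every $M>0$ there is a random variable $\X\ge1$ with
\begin{equation}\label{moment}
\E\exp(\X^s)\le C
\end{equation}
such that the following holds for all $\e>0$. If $\cL_\e(u)=F$ in $B_1$ and
\[
\Big(\fint_{B_1}|\nabla u|^p\Big)^{1/p}+\|F\|_{L^q(B_1)}^{1/(p-1)}\le M,
\]
then
\[
\Big(\fint_{B_r}|\nabla u|^p\Big)^{1/p}\le CM\qquad\text{for }\e\X\le r\le1.
\]
The constant $C$ depends only on $d,p,\alpha,\beta,\Lambda,q,s$. If $A$ is homogeneous of degree $p-1$ in $\xi$, then $\X$ does not depend on $M$. If $A$ is periodic, one may take $\X=1$.
\end{theorem}

\begin{theorem}\label{thm.bdy}
Let $\Omega$ be a Lipschitz domain with $0\in\partial\Omega$, and put $D_r=\Omega\cap B_r$. Suppose that, for some unit vector $e$, some $K\ge1$ and some $\mu\in(0,1)$,
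\begin{equation}\label{ext}
D_1\subset\{X:\ X\cdot e>-K|X|^{1+\mu}\}.
\end{equation}
For every $M>0$ there is $\X\ge1$ satisfying \eqref{moment} such that the following holds for all $\e>0$. If $\cL_\e(u)=F$ in $D_1$, $u=f$ on $\partial\Omega\cap B_1$, and
\[
\Big(\fint_{D_1}|\nabla u|^p\Big)^{1/p}+\|F\|_{L^q(D_1)}^{1/(p-1)}+\|\nabla f\|_{C^{0,\mu}(B_1)}\le M,
\]
then
\[
\Big(\fint_{D_r}|\nabla u|^p\Big)^{1/p}\le CM\qquad\text{for }\e\X\le r\le1.
\]
Now $C$ also depends on $K$, $\mu$ and the Lipschitz character of $\Omega$. The last two sentences of Theorem \ref{thm.int} remain true.
\end{theorem}

Condition \eqref{ext} holds, after a translation, at every boundary point of a bounded $C^{1,\mu}$ domain or of a convex domain. The next theorem is the convergence rate behind these estimates.

\begin{theorem}\label{thm.rate}
There is a deterministic field $\hA=\hA(\xi)$, satisfying \eqref{mono}--\eqref{cont} with $\alpha/\beta$ in place of $\alpha$ and a larger $\Lambda$, with the following property. Let $\Omega\subset B_1$ be a Lipschitz domain and $M>0$. There is $\X\ge1$ satisfying \eqref{moment} such that, if $|\nabla f|\le M$ and
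\[
\cL_\e(u_\e)=0=\nabla\cdot\hA(\nabla u_0)\ \text{ in }\Omega,\qquad u_\e=u_0=f\ \text{ on }\partial\Omega,
\]
then $\|u_\e-u_0\|_{L^\infty(\Omega)}\le CM\e^\kappa$ whenever $\e\X\le1$. Here $C$ and $\kappa>0$ depend only on $d,p,\alpha,\beta,\Lambda,s$ and $\Omega$.
\end{theorem}

Following \cite{SZ}, put $\delta(X)=\dist(X,\partial\Omega)$ and, for $P\in\partial\Omega$,
\[
\widetilde N_\e(G)(P)=\sup\Big\{\Big(\fint_{B(X,\delta(X)/2)}|G|^p\Big)^{1/p}:\ X\in\Gamma(P),\ \delta(X)\ge10\e\Big\}.
\]
Here $\Gamma(P)$ is a nontangential region of fixed aperture. We write $\widetilde N_\e^r$ when the supremum is further restricted to $\delta(X)\le r$.

\begin{corollary}\label{cor}
Let $A$ be periodic and let $\Omega$ be a bounded domain that is $C^{1,\mu}$ or convex. Suppose $\cL_\e(u)=F$ in $\Omega$ and $u=f$ on $\partial\Omega$. Put $M=\|F\|_{L^q(\Omega)}^{1/(p-1)}+\|\nabla f\|_{C^{0,\mu}(\R^d)}$. Then
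\begin{equation}\label{global}
\sup_{X\in\Omega,\ r\ge\e}\Big(\fint_{B(X,r)\cap\Omega}|\nabla u|^p\Big)^{1/p}\le CM,
\end{equation}
and in particular $\|\widetilde N_\e(\nabla u)\|_{L^\infty(\partial\Omega)}\le CM$. If $A=a(Y)|\xi|^{p-2}\xi$ with $a$ H\"older continuous, $\Omega$ is $C^{1,\mu}$ and $q=\infty$, then $\|\nabla u\|_{L^\infty(\Omega)}\le CM$ uniformly in $\e\in(0,1)$.
\end{corollary}

In a general Lipschitz domain the gradient need not be bounded, and the natural substitute is a reverse H\"older inequality. Suppose $u\ge0$ solves $\cL_\e(u)=0$ near a part of $\partial\Omega$ on which it vanishes. Extend $u$ by zero. Then $\omega=-\cL_\e(u)$ is a positive measure on the boundary; for a linear operator and its Green function, it is the harmonic measure. As in \cite{SZ}, set $\overline\omega(P)=\omega(\Delta_\e(P))/\sigma(\Delta_\e(P))$.

\begin{theorem}\label{thm.RH}
Let $A=\nabla_\xi W$ be periodic and let $\Omega$ be a bounded Lipschitz domain. There are $C_0,r_0>0$ such that the following holds. Let $Q\in\partial\Omega$ and $C_0\e\le r\le r_0$. Suppose $u\ge0$ solves $\cL_\e(u)=0$ in $D_{C_0r}(Q)$ and vanishes on $\Delta_{C_0r}(Q)$. Then, with $p'=p/(p-1)$,
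\[
\Big(\fint_{\Delta_r(Q)}\overline\omega^{\,p'}\Big)^{1/p'}\le C\fint_{\Delta_r(Q)}\overline\omega,
\qquad
\Big(\fint_{\Delta_r(Q)}\widetilde N_\e^r(\nabla u)^p\Big)^{1/p}\le\frac Cr\sup_{D_r(Q)}u .
\]
\end{theorem}

For linear operators the first inequality is the $B_2$ estimate of \cite{SZ}. For the $p$-Laplacian with constant coefficients, compare \cite{LN}. Theorems \ref{thm.int}--\ref{thm.rate} are the main results of the paper. We do not treat systems or the Neumann problem, and the exponent $\kappa$ is not optimal.

\subsection{Proof sketch}
The first ingredient is a stability property of the homogenized equation. For a solution $v$, and for $k\le1$ and small $\eta$, we show that
\begin{equation}\label{key}
|v(X)-v(Y)|\le k|X-Y|+\eta\ \text{ in }B_2
\quad\Longrightarrow\quad
|\nabla v|\le k+C\eta^\gamma\ \text{ in }B_{1/2}.
\end{equation}
The coefficient of $k$ on the right is exactly one. So, if $u_\e$ is close to a homogenized solution at every scale, its approximate Lipschitz constant grows by a summable amount from one scale to the next. There is no need to find an affine approximation.

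To prove \eqref{key}, we compare $v$ with all its translates at once. The envelope $v^\lambda=\sup_Z(v(\cdot+Z)-\lambda|Z|)$ is a subsolution, and its gradient has length exactly $\lambda$ on $\{v^\lambda>v\}$. This lets us run De Giorgi's iteration on these sets, with the slope $\lambda$ as the level. Comparison with translates is an old device, used in the Hilbert--Haar theory and in \cite{MS,KS,SZ}, and the envelopes are classical. We have not seen them combined in this way.

The second ingredient is the rate. By Meyers' estimate, the solution of a cell problem is H\"older continuous with respect to the fraction of blocks on which the coefficients are changed. Concentration of measure for the Hamming distance \cite{T} then controls its fluctuations, without linearizing the equation. The gluing of correctors on mesoscopic cubes follows \cite{AS}. The proof of Theorem \ref{thm.RH} combines the scheme of \cite{SZ} with a translation argument like Savar\'e's \cite{Sav}.

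\subsection{Notations}
\begin{itemize}
\item $B_r=B(0,r)$. For $P\in\partial\Omega$, $\Delta_r(P)=\partial\Omega\cap B(P,r)$ and $D_r(P)=\Omega\cap B(P,r)$. Surface measure is $\sigma$.
\item For a cube $\square$, $\|G\|_{t,\square}=(\fint_\square|G|^t)^{1/t}$.
\item $\gamma=1/(2d\beta)$ is fixed. The constants $C,c$ and the small exponent $\kappa>0$ may change from line to line. They never depend on $\e$, on $M$, or on the particular law of $A$.
\item $A_t(Y,\xi)=t^{1-p}A(Y,t\xi)$ for $t>0$. This field satisfies \eqref{mono}--\eqref{range} with the same constants, and it is the field associated with $u/t$.
\end{itemize}
H\"older's inequality gives integrated forms of \eqref{mono} and \eqref{cont}. If $\|G\|_p+\|H\|_p\le S$, then
\begin{equation}\label{integrated}
\begin{aligned}
\int(A(Y,G)-A(Y,H))\cdot(G-H)&\ge cS^{p-\beta}\|G-H\|_p^\beta,\\
\|A(Y,G)-A(Y,H)\|_{p'}&\le CS^{p-1-\alpha}\|G-H\|_p^\alpha .
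\end{aligned}
\end{equation}

\textbf{Organization.} Section \ref{sec.hom} proves \eqref{key} and its boundary version. Theorem \ref{thm.rate} is proved in Section \ref{sec.rate}, and Theorems \ref{thm.int} and \ref{thm.bdy} and Corollary \ref{cor} in Section \ref{sec.lip}. Section \ref{sec.RH} treats Lipschitz domains. The classical results that we quote are stated in the appendix.

\section{The homogenized equation}\label{sec.hom}

In this section $\hA=\hA(\xi)$ is any continuous field that satisfies \eqref{mono} and $|\hA(\xi)|\le\Lambda|\xi|^{p-1}$. Solutions are weak solutions of $\nabla\cdot\hA(\nabla v)=0$. A subsolution satisfies $\int\hA(\nabla v)\cdot\nabla\varphi\le0$ for all test functions $\varphi\ge0$.

\subsection{Two lemmas}

\begin{lemma}\label{lem.level}
Let $D\subset B_1$ be open. Let $v_1,v_2\in W^{1,p}(D)$ be a subsolution and a solution, respectively, with $\min\{|\nabla v_1|,|\nabla v_2|\}\le4$ a.e. Put $w=(v_1-v_2)_+$ in $D$ and $w=0$ elsewhere. Suppose that $w\le\eta\le1$ and that $\zeta w\in W_0^{1,p}(D)$ for every $\zeta\in C_0^\infty(B_1)$. Then, for $\frac12\le r<R\le1$,
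\[
\int_{B_r}|\nabla w|\le\frac{C\eta^\gamma}{(R-r)^{2p}}\,\big|\{w>0\}\cap B_R\big|^{1+\gamma}.
\]
\end{lemma}

\begin{proof}
Let $\Psi(t)=\min\{t^\beta,t^p\}$. On $\{w>0\}$ we have $|\nabla v_1|+|\nabla v_2|\le8+|\nabla w|$. Test the difference of the two equations with $\zeta^pw$, where $0\le\zeta\le1$ is a cutoff. Since $\beta\ge p$, \eqref{mono} gives
\[
\int\zeta^p\Psi(|\nabla w|)\le C\int\zeta^{p-1}(1+|\nabla w|)^{p-1}w|\nabla\zeta|.
\]
Apply Young's inequality on $\{|\nabla w|>1\}$ and use $w^p\le w$. For $\frac12\le\rho<\rho'\le1$ this yields
\[
\int_{B_\rho}\Psi(|\nabla w|)\le C(\rho'-\rho)^{-p}\int_{B_{\rho'}}w .
\]
Put $a=|\{w>0\}\cap B_R|$. For $0<\tau\le1$ and $t\ge0$ we have $t\le\tau+\tau^{1-\beta}\Psi(t)$. Hence, when $\rho'\le R$,
\begin{equation}\label{cacc}
\int_{B_\rho}|\nabla w|\le\tau a+C\tau^{1-\beta}(\rho'-\rho)^{-p}\int_{B_{\rho'}}w .
\end{equation}

Let $h=R-r$, $r_1=r+h/3$ and $r_2=r+2h/3$. With $\tau=1$, \eqref{cacc} gives $\int_{B_{r_2}}|\nabla w|\le Ch^{-p}a$. Apply the Sobolev inequality in $W^{1,1}$ to $w$ times a cutoff between $B_{r_1}$ and $B_{r_2}$. This gives $\int_{B_{r_1}}w\le Ch^{-p}a^{1+1/d}$. The same integral is also at most $\eta a$. Taking the geometric mean,
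\[
\int_{B_{r_1}}w\le Ch^{-p}\eta^{1/2}a^{1+1/(2d)}.
\]
Now use \eqref{cacc} with $\rho=r$, $\rho'=r_1$ and $\tau^\beta=\eta^{1/2}(a/|B_1|)^{1/(2d)}$. We obtain $\int_{B_r}|\nabla w|\le Ch^{-2p}\tau a$, and $\tau\le C\eta^\gamma a^\gamma$.
\end{proof}

\begin{lemma}\label{lem.sup}
The supremum of a uniformly bounded, equicontinuous family of solutions in a ball is a subsolution there.
\end{lemma}

\begin{proof}
This is standard; we recall the proof because $\hA$ is not assumed homogeneous. Let $v_1,v_2$ be subsolutions, let $\varphi\ge0$, and put $H=\min\{1,(v_1-v_2)_+/t\}$. Test the inequality for $v_1$ with $\varphi H$ and the one for $v_2$ with $\varphi(1-H)$, and add. The term containing $\nabla H$ is nonnegative by monotonicity. Letting $t\to0$ shows that $\max\{v_1,v_2\}$ is a subsolution.

The supremum $V$ is a locally uniform limit of finite maxima $V_n$. These are bounded in $W^{1,p}_{\rm loc}$ by Caccioppoli's inequality. Let $\zeta\ge0$ be a cutoff and let $t_n$ be the maximum of $|V-V_n|$ on its support. Testing with $\zeta(V_n-V+t_n)\ge0$ gives
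\[
\limsup_{n\to\infty}\int\zeta\,\hA(\nabla V_n)\cdot\nabla(V_n-V)\le0.
\]
By weak convergence and \eqref{integrated}, $\nabla V_n\to\nabla V$ in $L^p_{\rm loc}$. Thus $V$ is a subsolution.
\end{proof}

We shall also use the elementary fact behind De Giorgi's iteration. Given $b\ge1$, there is $c_*>0$ such that nonnegative numbers $a_j$ satisfy
\begin{equation}\label{DG}
a_0\le|B_1|,\quad a_{j+1}\le c_*b^ja_j^{1+\gamma}\qquad\Longrightarrow\qquad a_j\to0 .
\end{equation}

\subsection{Interior estimate}

\begin{theorem}\label{thm.stable}
There are $\eta_*>0$ and $C$, depending only on $d,p,\beta,\Lambda$, with the following property. Let $v\in C(\overline{B_2})$ be a solution in $B_2$, and suppose that
\[
|v(X)-v(Y)|\le k|X-Y|+\eta\qquad\text{for }X,Y\in\overline{B_2},
\]
where $0\le k\le1$ and $0<\eta\le\eta_*$. Then $|\nabla v|\le k+C\eta^\gamma$ a.e.\ in $B_{1/2}$.
\end{theorem}

\begin{proof}
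Let $\rho=C_1\eta^\gamma$, where $C_1\ge2$ is chosen below. Then $\eta\le\rho/2$. We take $\eta_*$ so small that $\rho\le1$. For $k+\rho\le\lambda\le k+2\rho$, define
\[
v^\lambda(X)=\max_{Y\in\overline{B_2}}\big(v(Y)-\lambda|X-Y|\big),\qquad w_\lambda=v^\lambda-v .
\]
The function $v^\lambda$ is Lipschitz with constant $\lambda\le3$. Also $0\le w_\lambda\le\eta$, and $w_\lambda$ is nonincreasing in $\lambda$.

A maximizer $Y$ satisfies $\lambda|X-Y|\le v(Y)-v(X)\le k|X-Y|+\eta$, so $|X-Y|\le\eta/\rho\le1/2$. Hence, in $B_{3/2}$,
\[
v^\lambda=\sup_{|Z|\le1/2}\big(v(\cdot+Z)-\lambda|Z|\big).
\]
By Lemma \ref{lem.sup}, $v^\lambda$ is a subsolution in $B_{3/2}$. So Lemma \ref{lem.level} applies to $w_\lambda$, with $D=B_1$.

Suppose that $w_\lambda(X)>0$ and that $v^\lambda$ is differentiable at $X$. The maximizer $Y$ is different from $X$, and $v^\lambda\ge v(Y)-\lambda|\cdot-Y|$ with equality at $X$. Therefore $|\nabla v^\lambda(X)|=\lambda$. It follows that, for $\lambda<\lambda'$,
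\begin{equation}\label{gap}
|\nabla w_{\lambda'}-\nabla w_\lambda|=|\nabla v^{\lambda'}-\nabla v^\lambda|\ge\lambda'-\lambda
\qquad\text{a.e. on }\{w_{\lambda'}>0\}.
\end{equation}

Put $\lambda_j=k+(2-2^{-j})\rho$, $r_j=\frac12+2^{-j-1}$ and $a_j=|\{w_{\lambda_j}>0\}\cap B_{r_j}|$. We use \eqref{gap}, and apply Lemma \ref{lem.level} to both $w_{\lambda_j}$ and $w_{\lambda_{j+1}}$. Since $\{w_{\lambda_{j+1}}>0\}\subset\{w_{\lambda_j}>0\}$, we get
\begin{equation}\label{recursion}
2^{-j-1}\rho\,a_{j+1}\le\int_{B_{r_{j+1}}}\big(|\nabla w_{\lambda_j}|+|\nabla w_{\lambda_{j+1}}|\big)\le C2^{2pj}\eta^\gamma a_j^{1+\gamma}.
\end{equation}
Thus $a_{j+1}\le(C/C_1)2^{(2p+1)j}a_j^{1+\gamma}$. If $C_1$ is large, \eqref{DG} gives $a_j\to0$. Consequently $v=v^{k+2\rho}$ in $B_{1/2}$, and this function has Lipschitz constant at most $k+2\rho$.
\end{proof}

Taking $k=0$ and dividing $v$ by $\eta_*^{-1}\osc_{B_2}v$ gives $\|\nabla v\|_{L^\infty(B_{1/2})}\le C\osc_{B_2}v$.

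\subsection{Boundary estimate}

\begin{theorem}\label{thm.stableb}
Let $D\subset B_1\cap\{x_d>0\}$ be open, and let $v\in W^{1,p}(D)\cap C(\overline D)$ be a solution in $D$. Let $\ell$ be affine with $|\nabla\ell|\le1$. Suppose that
\[
v\le\ell\ \text{ on }\partial D\cap B_1,\qquad v\le\ell+kx_d+\eta\ \text{ in }D,
\]
where $0\le k\le1$ and $0<\eta\le\eta_*$. Then $v\le\ell+(k+C\eta^\gamma)x_d$ in $D\cap B_{1/2}$.
\end{theorem}

\begin{proof}
Keep the notation $\rho,\lambda_j,r_j,a_j$ of the last proof, but now let $w_\lambda=(v-\ell-\lambda x_d)_+$, extended by zero. This function is continuous in $B_1$, vanishes on $\partial D\cap B_1$, and is at most $\eta$. The affine function $\ell+\lambda x_d$ is a solution with gradient at most $4$. So Lemma \ref{lem.level} applies.

Let $\lambda<\lambda'$. For almost every $x'$, if $(x',t)\in B_r$ and $w_{\lambda'}(x',t)>0$, then
\[
0<(\lambda'-\lambda)t<w_\lambda(x',t)\le\int_{\{t':\,(x',t')\in B_r\}}|\partial_dw_\lambda(x',t')|\,dt' .
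\]
This bounds the measure of the set of such $t$. Integrating in $x'$,
\[
(\lambda'-\lambda)\,|\{w_{\lambda'}>0\}\cap B_r|\le\int_{B_r}|\nabla w_\lambda|.
\]
Hence \eqref{recursion} holds again. After enlarging $C_1$ and decreasing $\eta_*$ if necessary, we conclude that $w_{k+2\rho}=0$ in $B_{1/2}$.
\end{proof}

The hypotheses on $\hA$ are invariant under rotations and under $\hA(\xi)\mapsto-\hA(-\xi)$. So Theorem \ref{thm.stableb} holds in any half-space, and it has a counterpart for lower bounds.

\section{Convergence rates}\label{sec.rate}

\subsection{Approximate correctors}

\begin{proposition}\label{prop.corr}
There is a deterministic field $\hA$, satisfying \eqref{mono}--\eqref{cont} with $(C,\alpha/\beta)$ in place of $(\Lambda,\alpha)$, such that the following holds for each $s<d$. Let $\xi\in\R^d$, $L=2^n$ with $n\ge0$, and $\square=Z+(0,L)^d$ with $Z\in\Z^d$. Outside an event of probability at most $Ce^{-L^s}$, there is $\phi\in W_0^{1,p}(\square)$ with $\|\nabla\phi\|_{p,\square}\le C|\xi|$ and
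\begin{equation}\label{corr}
\Big|\fint_\square\big(A(Y,\xi+\nabla\phi)-\hA(\xi)\big)\cdot\nabla\psi\Big|\le CL^{-\kappa}|\xi|^{p-1}\|\nabla\psi\|_{p,\square}
\end{equation}
for all $\psi\in W^{1,p}(\square)$.
\end{proposition}

\begin{proof}
For $\xi=0$ take $\phi=0$ and $\hA(0)=0$. Otherwise we replace $A$ by $A_{|\xi|}$ and assume $|\xi|=1$. By stationarity we may take $Z=0$, and we may assume that $L$ is large. All norms are averaged over $\square$.

\textbf{Step 1: a periodic problem with independent blocks.}
Fix $\tau\in(0,1/4)$ with $d-(d+2)\tau>s$. Let $m$ be the power of two with $L^\tau\le m<2L^\tau$. Consider the $N=(L/m)^d$ blocks $Z'+(1,m)^d$, where $Z'\in m\Z^d\cap[0,L)^d$. By \eqref{range} and stationarity, the restrictions of $A$ to the blocks are independent and identically distributed.

Let $A'$ be the $L$-periodic field that equals $A$ on the blocks and equals the $p$-Laplace field on the rest of $\square$. It satisfies \eqref{mono}--\eqref{cont}, possibly with a larger $\Lambda$. Its law is invariant under translations by $m\Z^d$, since these permute the blocks of the torus. Let $\chi$ be the $L$-periodic solution with mean zero of $\nabla\cdot A'(Y,\xi+\nabla\chi)=0$, and put
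\[
G=\xi+\nabla\chi,\qquad J=A'(Y,G),\qquad b_L=\E\fint_\square J .
\]
The energy estimate and Proposition \ref{prop.class}(i) give $\|G\|_{p_1}\le C$ for some $p_1>p$. Hence, for every measurable $E\subset\square$,
\begin{equation}\label{equi}
\|1_EG\|_p+\|1_EJ\|_{p'}\le C(|E|/|\square|)^\kappa .
\end{equation}

\textbf{Step 2: concentration.}
Let $A''$ be obtained from $A'$ by changing the field on at most $N/m$ blocks, and let $G'',J''$ be the corresponding quantities. Since $G-G''$ is a periodic gradient,
\[
\fint_\square\big(A''(Y,G)-A''(Y,G'')\big)\cdot(G-G'')=\fint_\square\big(A''(Y,G)-A'(Y,G)\big)\cdot(G-G'').
\]
The integrand on the right is supported in a fraction at most $1/m$ of $\square$. By \eqref{integrated} and \eqref{equi}, there is $\kappa_1\in(0,1)$ with
\begin{equation}\label{hamming}
\|G-G''\|_p+\|J-J''\|_{p'}\le Cm^{-\kappa_1}.
\end{equation}

Choose a negative power of two $\lambda$ with $\lambda^{d+1}\simeq m^{-\kappa_1}$. Divide $\square$ into $\lambda^{-d}$ cubes $\square'$ of side $\lambda L$. For large $L$, this side is a multiple of $m$. By the translation invariance in Step 1,
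\[
\E\fint_{\square'}G=\xi,\qquad\E\fint_{\square'}J=b_L .
\]
Let $\Theta$ be a component of $\fint_{\square'}G$ or of $\fint_{\square'}J$. Then $|\Theta|\le C\lambda^{-d}$. By \eqref{hamming}, changing at most $N/m$ blocks changes $\Theta$ by at most $C\lambda^{-d}m^{-\kappa_1}\le C\lambda$.

Let $\theta$ be a median of $\Theta$. Apply Proposition \ref{prop.tal} to the sets $\{\Theta\le\theta\}$ and $\{\Theta\ge\theta\}$, with $t=N/m$. It gives
\[
\PP(|\Theta-\theta|>C\lambda)\le4e^{-N/m^2},\qquad\text{where }N/m^2\ge cL^{d-(d+2)\tau}.
\]
In particular $|\E\Theta-\theta|\le C\lambda$. By a union bound, outside an event of probability at most $Ce^{-L^s}$,
\begin{equation}\label{averages}
\Big|\fint_{\square'}\nabla\chi\Big|+\Big|\fint_{\square'}(J-b_L)\Big|\le C\lambda\qquad\text{for all }\square'.
\end{equation}

\textbf{Step 3: cutting off.}
Assume \eqref{averages}. Compare a vector field $\Phi$ with its averages on the cubes $\square'$. Poincar\'e's inequality gives
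\begin{equation}\label{weak}
\begin{aligned}
\Big|\fint_\square\nabla\chi\cdot\Phi\Big|&\le C\lambda\big(\|\Phi\|_{p'}+L\|\nabla\Phi\|_{p'}\big),\\
\Big|\fint_\square(J-b_L)\cdot\Phi\Big|&\le C\lambda\big(\|\Phi\|_p+L\|\nabla\Phi\|_p\big).
\end{aligned}
\end{equation}
Given $g\in L^{p'}(\square)$ with mean zero, take $\Phi=\nabla\Delta^{-1}g$ on the torus in the first inequality. The Calder\'on--Zygmund estimate and duality yield $\|\chi\|_p\le C\lambda L$.

Put $t=\lambda^{1/3}$. Choose $\zeta\in C_0^\infty(\square)$ with $0\le\zeta\le1$, equal to one at distance at least $tL$ from $\partial\square$, and with $|\nabla^j\zeta|\le C(tL)^{-j}$ for $j=1,2$. Let $\phi=\zeta\chi$. By \eqref{equi},
\[
\|\xi+\nabla\phi-G\|_p\le C(t^\kappa+\lambda/t).
\]
The fields $A$ and $A'$ differ on a fraction at most $d/m$ of $\square$. So \eqref{integrated} and \eqref{equi} give $\|A(Y,\xi+\nabla\phi)-J\|_{p'}\le CL^{-\kappa}$.

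Now let $\psi\in W^{1,p}(\square)$ have mean zero. Since $J$ is divergence free,
\[
\fint_\square(J-b_L)\cdot\nabla\psi=\fint_\square(1-\zeta)(J-b_L)\cdot\nabla\psi-\fint_\square(J-b_L)\cdot\psi\nabla\zeta .
\]
By \eqref{equi} and \eqref{weak}, this is at most $C(t^\kappa+\lambda t^{-2})\|\nabla\psi\|_p$ in absolute value. We have proved \eqref{corr} with $b_L$ in place of $\hA(\xi)$.

\textbf{Step 4: the limit of $b_L$.}
Suppose that $\phi$ and $\phi'$ satisfy \eqref{corr} in the same cube, with vectors $b$ and $b'$ in place of $\hA(\xi)$. Take $\psi=\phi-\phi'$. The constant vectors drop out, and \eqref{integrated} gives $\|\nabla\phi-\nabla\phi'\|_p\le CL^{-\kappa}$. The two fluxes then differ by at most $CL^{-\kappa}$ in $L^{p'}$. Taking $\psi$ linear, we get $|b-b'|\le CL^{-\kappa}$.

For large $L$, the construction succeeds with positive probability simultaneously in $(0,2L)^d$ and in its $2^d$ dyadic subcubes. The functions $\phi$ of the subcubes fit together to give a function that satisfies \eqref{corr} in $(0,2L)^d$ with the vector $b_L$. Hence $|b_L-b_{2L}|\le CL^{-\kappa}$. So $b_L$ converges to a vector $\hA(\xi)$, with $|b_L-\hA(\xi)|\le CL^{-\kappa}$, and \eqref{corr} follows. The same comparison shows that $\hA$ does not depend on $s$, and that the field obtained from $A_t$ is $(\hA)_t$.

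\textbf{Step 5: structure of $\hA$.}
By construction $|\hA(\xi)|\le C|\xi|^{p-1}$. Let $\xi\ne\xi'$ be arbitrary, and put $S=|\xi|+|\xi'|$. For large $L$, choose a realization for which both correctors $\phi,\phi'$ exist in $\square$. Put $H=\xi+\nabla\phi$ and $H'=\xi'+\nabla\phi'$. Then $\|H-H'\|_p\ge|\xi-\xi'|$.

Use \eqref{corr} with $\nabla\psi=H-H'$, and then with $\psi$ linear. Together with \eqref{integrated}, this gives, as $L\to\infty$,
\begin{align*}
cS^{p-\beta}\|H-H'\|_p^\beta&\le(\hA(\xi)-\hA(\xi'))\cdot(\xi-\xi')+o(1),\\
|\hA(\xi)-\hA(\xi')|&\le CS^{p-1-\alpha}\|H-H'\|_p^\alpha+o(1).
\end{align*}
The first line proves \eqref{mono}. It also gives $\|H-H'\|_p^\beta\le CS^{\beta-1}|\xi-\xi'|+o(1)$. The second line then proves \eqref{cont} with exponent $\alpha/\beta$.
\end{proof}

\subsection{The minimal scale}\label{sub.scale}
Fix $s<s_1<d$, and fix $\tau\in(0,1/2)$ with $(1-\tau)s_1>s$. For $R=2^n$, let $L$ be the power of two with $\frac12R^{1-\tau}<L\le R^{1-\tau}$, and put $h=L/R$. Apply Proposition \ref{prop.corr}, with exponent $s_1$, to every pair $(\square,\xi)$ such that
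\[
\square\subset B_R\text{ is a cube of the grid }L\Z^d,\qquad\xi\in h\Z^d,\qquad|\xi|\le h^{-d}.
\]
Call $R$ \emph{good} if none of the exceptional events occurs. There are at most $CR^C$ pairs, so
\[
\PP(R\text{ is not good})\le CR^C\exp(-cR^{(1-\tau)s_1}).
\]
Let $\X(A)$ be the least power $2^n\ge1$ such that all $2^{n'}\ge2^n$ are good. Then $\X(A)$ satisfies \eqref{moment}. For a periodic field it is deterministic, and hence at most $C$.

\subsection{Dirichlet problem}
Call an open set $D\subset B_1$ \emph{$K$-regular} if, for all $P\in\partial D$ and $0<t<1$,
\[
|B(P,t)\setminus D|\ge K^{-1}t^d,\qquad|\{X\in D:\dist(X,\partial D)<t\}|\le Kt .
\]
The intersection of a Lipschitz domain with a ball has this property.

\begin{theorem}\label{thm.error}
Let $D$ be $K$-regular and suppose that $\e\X(A)\le1$. Let $\cL_\e(u)=F$ in $D$, where
\[
\|\nabla u\|_{L^{p_1}(D)}+[u]_{C^{0,\vartheta}(\overline D)}\le K
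\]
for some $p_1>p$ and $\vartheta>0$. Let $v$ solve $\nabla\cdot\hA(\nabla v)=0$ in $D$ with $v-u\in W_0^{1,p}(D)$. Then
\[
\|u-v\|_{L^\infty(D)}\le C\big(\e+\|F\|_{L^q(D)}\big)^\kappa ,
\]
where $C$ and $\kappa$ may also depend on $K,p_1,\vartheta$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop.class}(ii), $v$ satisfies the same bounds as $u$, with smaller exponents and a larger constant. So we may assume that $\e$ and $\|F\|_{L^q}$ are small. Let $R$ be the power of two with $1\le\e R<2$. It is good. Let $L$ and $h$ be as in Subsection \ref{sub.scale}.

Consider the cubes $\square$ of the grid $\e L\Z^d$ that lie in $D$ at distance at least $\sqrt h$ from $\partial D$. Their side is comparable to $h$. Let $\xi_\square\in h\Z^d$ be a point nearest to $\fint_\square\nabla v$. Then $|\xi_\square|\le Ch^{-d/p}\le h^{-d}$. Put $\Xi=\sum_\square\xi_\square1_\square$. We claim that
\begin{equation}\label{piecewise}
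\|\nabla v-\Xi\|_{L^p(D)}\le Ch^\kappa .
\end{equation}
The part of $D$ outside the cubes has measure at most $C\sqrt h$. There the claim follows from the higher integrability of $\nabla v$.

For the remaining part, choose a cutoff $\zeta$ that equals one on the cubes, is supported at distance at least $\sqrt h/2$ from $\partial D$, and satisfies $|\nabla\zeta|\le Ch^{-1/2}$. For $|Z|\le2\sqrt d\,h$, put $v_Z=v(\cdot+Z)$. Testing the equations for $v$ and $v_Z$ with $\zeta(v_Z-v)$ gives
\[
\int\zeta\,\big(\hA(\nabla v_Z)-\hA(\nabla v)\big)\cdot(\nabla v_Z-\nabla v)\le Ch^{-1/2}|Z|\le Ch^{1/2}.
\]
By \eqref{integrated}, the $L^p$ norm of $\nabla v_Z-\nabla v$ over the cubes is at most $Ch^{1/(2\beta)}$. Averaging in $Z$ proves \eqref{piecewise}.

Since $R$ is good, each pair $(\e^{-1}\square,\xi_\square)$ has a corrector $\phi_\square$. Put $\phi=\sum_\square\e\phi_\square(X/\e)\in W_0^{1,p}(D)$. Then $\|\nabla\phi\|_{L^p}\le C$ and $\|\phi\|_{L^p}\le Ch$. Summing \eqref{corr} over the cubes and using H\"older's inequality, we obtain
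\[
\Big|\int_D\big(A(X/\e,\Xi+\nabla\phi)-\hA(\Xi)\big)\cdot\nabla\psi\Big|\le CL^{-\kappa}\|\nabla\psi\|_{L^p}
\]
for $\psi\in W_0^{1,p}(D)$. By \eqref{piecewise} and \eqref{integrated}, we may replace $\Xi$ by $\nabla v$ at the cost of $Ch^\kappa\|\nabla\psi\|_{L^p}$. The equation for $v$ then gives
\[
\Big|\int_DA(X/\e,\nabla v+\nabla\phi)\cdot\nabla\psi\Big|\le C\e^\kappa\|\nabla\psi\|_{L^p}.
\]
Since $q>d$, we also have $|\int_DF\psi|\le C\|F\|_{L^q}\|\nabla\psi\|_{L^p}$.

Take $\psi=u-v-\phi$ and use \eqref{integrated} once more. This gives $\|\nabla\psi\|_{L^p}\le C(\e+\|F\|_{L^q})^\kappa$, and hence a bound of the same form for $\|u-v\|_{L^p}$. Finally $u-v$, extended by zero, is H\"older continuous on $\R^d$ with norm at most $C$. Interpolation gives the $L^\infty$ estimate.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.rate}}]
Put $\X=\X(A_M)$. Apply Theorem \ref{thm.error} to $u_\e/M$ in $D=\Omega$, with $F=0$. Its hypotheses hold by Proposition \ref{prop.class}(ii).
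\end{proof}

\section{Large-scale Lipschitz estimates}\label{sec.lip}

\subsection{Normalization}
The two main theorems use the same sequence of scales. In the interior case put $\Omega=\R^d$, and let $f$ be the mean of $u$ over $B_1$. In both cases subtract a constant so that $f(0)=0$.

Let $\nu\in(0,1/4)$ be a small constant, fixed below. Replace $u$ by $\nu u/M$ and $A$ by $A_{M/\nu}$, and let $\X=\X(A_{M/\nu})$. If $A$ is homogeneous, this field does not depend on $M$. After the replacement, $\|F\|_{L^q}\le1$ and $\|\nabla f\|_{C^{0,\mu}}\le\nu$. By Poincar\'e's inequality and Proposition \ref{prop.class}(i), $|u|\le C\nu$ in $D_{1/2}$.

Put $r_j=\nu^{1/2}16^{-j}$, and let $j_*$ be the last index with $r_{j_*}\ge\e\X/\nu$. If there is no such index, then $\e\X\ge\nu^{3/2}$ and both theorems are trivial. The function $u_j(X)=u(r_jX)/r_j$ solves
\[
\cL_{\e/r_j}(u_j)=F_j\ \text{ in }\Omega^j\cap B_1,\qquad\Omega^j=r_j^{-1}\Omega,\qquad\|F_j\|_{L^q}\le r_j^{1-d/q}.
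\]
Its boundary values are $f_j(X)=f(r_jX)/r_j$.

Suppose that $j\le j_*$ and that the oscillation of $u_j$ in $\Omega^j\cap B_1$ is at most $6$. By Proposition \ref{prop.class}(i), Theorem \ref{thm.error} applies in $\Omega^j\cap B_{1/2}$. So there is a homogenized solution $v_j$ in that set, equal to $u_j$ on its boundary, with
\begin{equation}\label{approx}
|u_j-v_j|\le\theta_j:=C\big(\e/r_j+r_j^{1-d/q}\big)^\kappa+Kr_j^\mu .
\end{equation}
The last term is included for the boundary case, and is omitted in the interior case. The constants here do not depend on $\nu$.

Define two sequences by
\[
k_0=0,\quad\eta_0=C_2\nu^{1/2},\qquad k_{j+1}=k_j+C_2(\eta_j+\theta_j)^\gamma,\quad\eta_{j+1}=48\theta_j,
\]
where $C_2$ is a large constant independent of $\nu$. We have $\e/r_{j_*}\le\nu$ and $r_0=\nu^{1/2}$. Summing geometric series gives $\sum_{j\le j_*}\theta_j^\gamma\le C\nu^\kappa$. We fix $\nu$ so small that, for all $j\le j_*$,
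\begin{equation}\label{small}
k_{j+1}\le1,\qquad\eta_j+\theta_j\le\tfrac1{16}\min\{\eta_*,1\}.
\end{equation}

\subsection{Interior and boundary estimates}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.int}}]
We show by induction that, for $j\le j_*$,
\begin{equation}\label{ind}
|u_j(X)-u_j(Y)|\le k_j|X-Y|+\eta_j\qquad\text{for }X,Y\in B_1 .
\end{equation}
This holds for $j=0$, because $|u|\le C\nu$ in $B_{1/2}$.

Assume \eqref{ind} for some $j<j_*$. By \eqref{small}, the oscillation of $u_j$ is at most $3$, so \eqref{approx} is available. Thus $v_j$ satisfies \eqref{ind} in $\overline{B_{1/2}}$ with $\eta_j+2\theta_j$ in place of $\eta_j$. Theorem \ref{thm.stable}, applied to $4v_j(X/4)$, gives $|\nabla v_j|\le k_{j+1}$ in $B_{1/8}$. Hence
\[
|u_j(X)-u_j(Y)|\le k_{j+1}|X-Y|+2\theta_j\qquad\text{for }X,Y\in B_{1/8}.
\]
Rescaling by the factor $16$ gives \eqref{ind} for $j+1$.

By \eqref{ind} and Proposition \ref{prop.class}(i), $\fint_{B_{r_j/2}}|\nabla u|^p\le C$ for all $j\le j_*$. Every $r\in[\e\X,1]$ is comparable, with constants depending on $\nu$, to one of these radii. So the estimate holds for all such $r$, and it remains to undo the normalization. If $A$ is periodic, then $\X\le C$, and the range $\e\le r\le\e\X$ costs only a constant factor.
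\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.bdy}}]
Write $x_d=X\cdot e$ and $\ell(X)=\nabla f(0)\cdot X$. We show by induction that, for $j\le j_*$,
\begin{equation}\label{indb}
|u_j-\ell|\le k_j(x_d)_++\eta_j\qquad\text{in }\Omega^j\cap B_1 .
\end{equation}
The case $j=0$ is again clear. Assume \eqref{indb} for some $j<j_*$. Then $|u_j|\le3$, so \eqref{approx} is available. By \eqref{ext} and the bound on $f$, we have $x_d+\theta_j>0$ in $\Omega^j\cap B_1$, and $|f_j-\ell|\le\theta_j$ in $B_1$. Therefore
\begin{align*}
v_j&\le\ell+\theta_j&&\text{on }\partial\Omega^j\cap B_{1/2},\\
v_j&\le(\ell+\theta_j)+k_j(x_d+\theta_j)+\eta_j&&\text{in }\Omega^j\cap B_{1/2}.
\end{align*}

Apply Theorem \ref{thm.stableb}, after rescaling, in the ball $B(-\theta_je,1/4)\subset B_{1/2}$. The affine function is $\ell+\theta_j$ and the height variable is $x_d+\theta_j$. We get
\[
v_j\le\ell+\theta_j+k_{j+1}(x_d+\theta_j)\qquad\text{in }\Omega^j\cap B(-\theta_je,1/8).
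\]
This set contains $\Omega^j\cap B_{1/16}$. There we obtain $u_j-\ell\le k_{j+1}(x_d)_++3\theta_j$. The lower bound is proved in the same way, and rescaling gives \eqref{indb} for $j+1$. The proof ends as before, using Proposition \ref{prop.class}(i) at the boundary.
\end{proof}

\subsection{Global and full-scale estimates}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
The energy estimate gives $\|\nabla u\|_{L^p(\Omega)}\le CM$. Every translate of $A$ is periodic and has the same constants. So Theorems \ref{thm.int} and \ref{thm.bdy} apply at every center, with $\X=1$.

Let $X\in\Omega$ and $r\ge\e$, and let $P$ be a boundary point nearest to $X$. If $r\ge\delta(X)$, apply Theorem \ref{thm.bdy} at $P$ with radius $2r$; when $2r>1$ the energy estimate suffices. If $r<\delta(X)$, the same argument bounds the average over $B(X,\delta(X))$. Theorem \ref{thm.int}, rescaled to that ball, then bounds the average over $B(X,r)$. This proves \eqref{global}.

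For the last assertion, \eqref{global} and Proposition \ref{prop.class}(i) show that the function $Y\mapsto(u(X+\e Y)-u(X))/(\e M)$ is bounded by $C$ where $|Y|\le2$. It solves a $p$-Laplace equation with a H\"older coefficient and a bounded right-hand side. Its domain and its boundary values are $C^{1,\mu}$, uniformly in $\e$. The local $C^1$ estimates of \cite{Tol,Lie} bound its gradient at $Y=0$.
\end{proof}

\section{Large-scale $\cL_\e$-harmonic measure}\label{sec.RH}

We work under the hypotheses of Theorem \ref{thm.RH}, with $u$ extended by zero and $W(Y,0)=0$. The constant $C_0$ is taken large, and $r_0$ small, in terms of $\Omega$ and the aperture of $\Gamma$. Write $m(P,t)=\sup_{D_t(P)}u$.

\begin{lemma}\label{lem.rellich}
We have
\[
\frac1\e\int_{D_{3r}(Q)\cap\{\delta<2\e\}}|\nabla u|^p\le\frac Cr\int_{D_{5r}(Q)}|\nabla u|^p .
\]
\end{lemma}

\begin{proof}
Near $Q$ the domain lies above a Lipschitz graph. The cone of upward directions contains a lattice vector of bounded length. So there is $Z\in\e\Z^d$, with $|Z|\le C\e\le r$, such that $u_Z=u(\cdot-Z)$ vanishes in $B(Q,4r)$ both outside $\Omega$ and on $\{\delta<2\e\}$.

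Let $\zeta\in C_0^\infty(B(Q,4r))$ be a cutoff equal to one on $B(Q,3r)$, and put $I=\frac\e r\int_{D_{5r}(Q)}|\nabla u|^p$. We omit the argument $X/\e$ of $A$ and $W$. Testing the equation with $\zeta(u_Z-u)$ gives
\[
\Big|\int\zeta\,A(\nabla u)\cdot(\nabla u_Z-\nabla u)\Big|\le CI .
\]
By periodicity,
\[
\Big|\int\zeta\,\big(W(\nabla u_Z)-W(\nabla u)\big)\Big|=\Big|\int\big(\zeta(\cdot+Z)-\zeta\big)W(\nabla u)\Big|\le CI .
\]
Therefore
\[
\int\zeta\,\big[W(\nabla u_Z)-W(\nabla u)-A(\nabla u)\cdot(\nabla u_Z-\nabla u)\big]\le CI .
\]
The bracket is nonnegative, since $W$ is convex. Where $\nabla u_Z=0$, it equals
\[
\int_0^1\big(A(\nabla u)-A(t\nabla u)\big)\cdot\nabla u\,dt,
\]
which is at least $c|\nabla u|^p$ by \eqref{mono}.
\end{proof}

The next lemma is well known for the $p$-Laplacian; see \cite{LN}. We include the usual proof.

\begin{lemma}\label{lem.measure}
For $P\in\Delta_{2r}(Q)$ and $0<t\le2r$,
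\[
c\Big(\frac{m(P,t)}t\Big)^{p-1}\le\frac{\omega(\Delta_t(P))}{t^{d-1}}\le C\Big(\fint_{B(P,2t)}|\nabla u|^p\Big)^{1/p'} .
\]
\end{lemma}

\begin{proof}
The upper bound follows by testing with a cutoff. For the lower bound, rescale so that $t=1$ and $m(P,1)=1$. By Proposition \ref{prop.class}(i) and (iii), we have $m(P,1/2)\ge c$ and $\|\nabla u\|_{L^p(B(P,1))}\le C$.

Let $U$ solve the equation in the whole ball $B(P,1)$, with $U=u$ on the sphere. By comparison, $u\le U\le1$. Harnack's inequality gives $U\ge c_1>0$ in $B(P,1/2)$. The boundary H\"older estimate gives $u\le c_1/2$ in a ball $B(P,c)$. So $\|\nabla(U-u)\|_{L^p}\ge c$ by Poincar\'e's inequality. Finally, by \eqref{integrated} and $0\le U-u\le1$,
\[
c\le\int\big(A(\nabla U)-A(\nabla u)\big)\cdot\nabla(U-u)=-\int A(\nabla u)\cdot\nabla(U-u)\le\omega(\Delta_1(P)).\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.RH}}]
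Use the upper bound of Lemma \ref{lem.measure} with $t=\e$, and integrate in $P$. Then apply Lemma \ref{lem.rellich} and Proposition \ref{prop.class}(i) and (iii). This gives
\begin{equation}\label{upper}
\fint_{\Delta_{2r}(Q)}\overline\omega^{\,p'}\le\frac C{\e r^{d-1}}\int_{D_{3r}(Q)\cap\{\delta<2\e\}}|\nabla u|^p\le C\Big(\frac{m(Q,r)}r\Big)^p .
\end{equation}
For $P\in\Delta_r(Q)$ and $2\e\le t\le r$, Fubini's theorem gives $\omega(\Delta_{t/2}(P))\le C\int_{\Delta_t(P)}\overline\omega$. Hence, by the lower bound of Lemma \ref{lem.measure} and Proposition \ref{prop.class}(iii),
\begin{equation}\label{lower}
\Big(\frac{m(P,t)}t\Big)^{p-1}\le C\fint_{\Delta_t(P)}\overline\omega .
\end{equation}
The reverse H\"older inequality follows from \eqref{upper} and from \eqref{lower} with $(P,t)=(Q,r)$.

Now let $X\in\Gamma(P)$ and $t=\delta(X)\in[10\e,r]$. By Caccioppoli's inequality and Proposition \ref{prop.class}(iii), the $L^p$ average of $\nabla u$ over $B(X,t/2)$ is at most $Cm(P,t)/t$. So \eqref{lower} gives
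\[
\widetilde N_\e^r(\nabla u)^{p-1}\le C\,\mathcal M\big(\overline\omega\,1_{\Delta_{2r}(Q)}\big)\qquad\text{on }\Delta_r(Q),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator on $\partial\Omega$. Its boundedness on $L^{p'}$, together with \eqref{upper}, proves the second inequality.
\end{proof}

\appendix
\section{Classical estimates}

The next proposition uses only the bounds $A\cdot\xi\ge\Lambda^{-1}|\xi|^p$ and $|A|\le\Lambda|\xi|^{p-1}$. Its constants are therefore independent of $\e$. For the H\"older, Harnack and Meyers estimates see \cite[Chapters 6 and 7]{Giu}, and for the global Meyers estimate see \cite{KK}. The last assertion is Carleson's estimate. It follows from the Harnack and boundary H\"older estimates by the argument of \cite{CFMS}, which does not use linearity.

\begin{proposition}\label{prop.class}
\textup{(i)} Let $\Omega$ be a Lipschitz domain with $0\in\partial\Omega$, or let $\Omega=\R^d$ and let $f$ be constant. Suppose that $\cL_\e(u)=F$ in $D_1$ and $u=f$ on $\partial\Omega\cap B_1$. There are $p_1>p$ and $\vartheta>0$ such that
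\begin{multline*}
\|u-f(0)\|_{C^{0,\vartheta}(\overline{D_{1/2}})}+\|\nabla u\|_{L^{p_1}(D_{1/2})}\\
\le C\Big(\|u-f(0)\|_{L^p(D_1)}+\|\nabla f\|_{L^\infty(B_1)}+\|F\|_{L^q(D_1)}^{1/(p-1)}\Big).
\end{multline*}

\textup{(ii)} Let $D$ be $K$-regular, and let $g\in W^{1,p_1}(D)\cap C^{0,\vartheta}(\overline D)$ with $p_1>p$ and $\vartheta>0$. Suppose that $\cL_\e(v)=0$ in $D$ and $v-g\in W_0^{1,p}(D)$. Then $v=g$ on $\partial D$, and for some $p_2>p$ and $\vartheta_2>0$,
\[
\|\nabla v\|_{L^{p_2}(D)}\le C\|\nabla g\|_{L^{p_1}(D)},\qquad[v]_{C^{0,\vartheta_2}(\overline D)}\le C[g]_{C^{0,\vartheta}(\overline D)} .
\]

\textup{(iii)} Nonnegative solutions of $\cL_\e(u)=0$ satisfy Harnack's inequality. Moreover, let $\Omega$ be a bounded Lipschitz domain and $b\ge1$. There are $C,C'$ such that, if $C't$ is small and $u\ge0$ is a solution in $D_{C't}(P)$ that vanishes on $\Delta_{C't}(P)$, then
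\[
\sup_{D_{bt}(P)}u\le C\sup_{D_t(P)}u .
\]
\end{proposition}

\begin{proposition}[{\cite[Proposition 2.1.1]{T}}]\label{prop.tal}
Let $\PP$ be a product of $N$ copies of a probability measure on a Polish space, and let $E$ be a Borel set with $\PP(E)>0$. The set of points that differ from every point of $E$ in at least $t$ coordinates has probability at most $e^{-t^2/N}/\PP(E)$.
\end{proposition}

In Proposition \ref{prop.corr} we apply this to the space of fields on one block that satisfy \eqref{mono}--\eqref{cont}, with the topology of $L^1$ convergence for each $\xi$. This space is Polish. By \eqref{integrated}, the solution of the periodic problem depends continuously on the fields in the blocks.

\end{document}
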